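# Online Paging and Load Balancing under Arbitrary Norms

Claude

*Autonomous unpublished manuscript*

## Abstract

Min-max paging minimizes the $\ell_\infty$ norm of the vector of page faults. We study what online algorithms can achieve when $\ell_\infty$ is replaced by an arbitrary monotone norm on $\mathbb R^n$.

The worst-case randomized competitive ratio is $n^{1/2\pm o(1)}$ for load balancing, fractional covering, fractional packing, and paging with a growing cache. This rules out the polylogarithmic guarantees sought in recent work. For vertex cover the answer is different: it is $\tilde\Theta(n^{1/3})$.

For every individual norm and every sufficiently large cache, the ratio of multi-user paging factors into the classical paging ratio and the load-balancing ratio of the norm. For symmetric norms we give an optimal $O(\log n)$-competitive load-balancing algorithm, improving on $O(\log^2 n)$.

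## 1. Introduction

### 1.1 Problems

A norm $N$ on $\mathbb R^n$ is *monotone* if $N(x)\le N(y)$ whenever $|x|\le |y|$ coordinatewise. It is *symmetric* if it is also invariant under permutations of the coordinates. The norm is known in advance. We write $x(S)=\sum_{i\in S}x_i$ and $H_n=\sum_{j\le n}1/j$.

- **Paging.** There are $n$ pages and a cache of size $k$. The cost is $N(x)$, where $x_i$ counts the fetches of page $i$.
- **Multi-user paging.** There is a finite set of pages, each with a positive fetch cost and an owner in $[n]$. Now $x_i$ is the total cost of fetching pages of user $i$. This includes the previous problem.
- **Load balancing.** Jobs $p\in(0,\infty]^n$ arrive. An integral algorithm adds one vector $p_ie_i$ with $p_i<\infty$ to its load $x$. A fractional algorithm adds a convex combination of these vectors. The cost is $N(x)$.
- **Covering.** Sets $S\subseteq[n]$ arrive, and the algorithm increases $x\ge0$ so that $x(S)\ge1$. The cost is $N(x)$. *Vertex cover* is the case $|S|=2$.
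- **Packing.** Coordinates arrive, and the algorithm fixes $x_i\ge0$ when $i$ arrives. It maximizes $\sum_i x_i$ subject to $N(x)\le1$.

Randomized algorithms face an oblivious adversary. For paging and load balancing, competitive ratios allow an additive constant independent of the input sequence.

Let $\beta(N)$ be the infimum of the competitive ratios achievable for fractional load balancing. By convexity, randomization does not change it.

### 1.2 Previous results

Menache and Singh [MS] studied multi-user paging with convex costs. Chiplunkar, Henzinger, Kale and Vötsch [CHKV] introduced min-max paging and proved randomized bounds of $\Omega(\log n)$ and $O(\log^2n\log k)$. Gupta, Kumar and Panigrahi [GKP] obtained the tight bound $\Theta(\log n\log k)$. Their reduction to weighted paging covers a class of convex objectives. For $\ell_p$ it gives the tight ratios $\Theta(p\log k)$ (randomized) and $\Theta(pk)$ (deterministic).

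A parallel line of work asks how far polylogarithmic guarantees extend beyond $\ell_p$. Nagarajan and Shen [NS] raised this question for covering. Kesselheim, Molinaro and Singla [KMS24] asked for polylogarithmic ratios for packing with an arbitrary monotone norm. They also proposed seeking packing and covering algorithms whose guarantees depend only on the ambient dimension.

They showed that their own method, supermodular approximation, can lose $\Omega(\sqrt n)$, but this does not bound other algorithms. Indeed, their companion question about stochastic probing was later answered positively for all monotone norms [LLZ]. To our knowledge, the previous lower bounds for randomized paging and the fractional problems above were at most polylogarithmic in $n$.

For load balancing with symmetric norms, the best known ratio was $O(\log^2 n)$, even fractionally [KMS23, KMS24, KMPS]. The lower bound for $\ell_\infty$ is $\Omega(\log n)$ [ANR].

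### 1.3 New results

**Theorem 1 (the exponent for general norms is 1/2).**

(a) For every $n$ there is a monotone norm on $\mathbb R^n$ for which every randomized fractional algorithm for load balancing, covering or packing has competitive ratio at least
$$\sqrt n\cdot\exp\big(-O(\log^{2/3}n)\big).$$
For load balancing and covering this holds even against the integral optimum.

(b) For every $\varepsilon>0$ there is $k_0$ with the following property. For all $k\ge k_0$ and $n\ge2k$, some monotone norm forces every randomized paging algorithm on $n$ pages to have ratio $\Omega_\varepsilon(n^{1/2-\varepsilon})$. For all $k\ge2$ and $n\ge 2k$, some monotone norm forces ratio $\Omega(n^{1/3})$.

The exponent $1/2$ is optimal. John's ellipsoid gives $O(\sqrt n)$ for load balancing and $O(\sqrt n\log n)$ for fractional covering and packing (Section 3.1). The next theorem then gives $O(\sqrt n\log k)$ for paging.

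Let $R_{\rm det}(N,k)$ and $R_{\rm rand}(N,k)$ be the optimal deterministic and randomized ratios for multi-user paging, with a supremum over finite page sets, owners and costs.

**Theorem 2 (factorization for every norm).** For every monotone norm $N$ on $\mathbb R^n$ and every $k\ge2$,
$$R_{\rm det}(N,k)\le k\,\beta(N),\qquad R_{\rm rand}(N,k)\le O(\log k)\,\beta(N).$$
If $k\ge2n$, then
$$R_{\rm det}(N,k)\ge(k+1-2n)\,\beta(N),\qquad R_{\rm rand}(N,k)\ge H_{\lfloor (k+1)/n\rfloor-1}\,\beta(N).$$

Thus $R_{\rm det}\sim k\beta(N)$ as $k\to\infty$. For $k\ge\max(2,n^2)$ we have $R_{\rm rand}=\Theta(\beta(N)\log k)$, with absolute constants.

**Theorem 3 (symmetric norms).** For every symmetric norm, integral and fractional load balancing have deterministic $60H_n$-competitive algorithms. Consequently, multi-user paging has deterministic ratio $O(k\log n)$ and randomized ratio $O(\log k\log n)$.

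So, up to constants, no symmetric norm is harder than $\ell_\infty$ for load balancing.

**Theorem 4 (the exponent for vertex cover is 1/3).** For every monotone norm, online vertex cover has a deterministic integral $O(n^{1/3}\log n)$-competitive algorithm. For some monotone norms, every randomized fractional algorithm has ratio $\Omega(n^{1/3})$.

All the lower bounds are unconditional. We make no running-time claims for the upper bounds.

## 2. Lower bounds

### 2.1 Hard set systems

A *hard system* with parameters $(J,K,I)$, where $I\ge1$, consists of a ground set $X$ and a finite probability space. Each outcome $\omega$ specifies pairwise disjoint $K$-element sets $S_1,\dots,S_J\subseteq X$. It also specifies two sets $V(\omega)$ and $W(\omega)$, each consisting of one element from every $S_j$. We require:

- **(H1)** Conditional on $S_1,\dots,S_j$, the element of $W\cap S_j$ is uniform in $S_j$.
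- **(H2)** $|V(\omega)\cap W(\omega')|\le I$ for all outcomes $\omega,\omega'$.

The *gap* of the system is $\Gamma=J/(KI)$.

**Lemma 5.** A hard system yields a monotone norm on $\mathbb R^X$ for which load balancing, covering with sets of size $K$, and packing all have ratio at least $\Gamma$. For every $k\ge K$, it also yields a norm for which randomized paging on $|X|+k-K+1$ pages has ratio at least $\Gamma/2$.

*Proof.* Define
$$N(x)=\max\Big\{\|x\|_\infty,\ \max_{\omega}\sum_{i\in W(\omega)}|x_i|\Big\}.$$
By (H2), $N(\mathbf 1_{V(\omega)})\le I$ for every $\omega$. Draw $\omega$ and present $S_1,\dots,S_J$ in order. By (H1), in expectation a $1/K$ fraction of the mass that an online algorithm has put on $S_j$ by the end of stage $j$ lies in $W$.

*Load balancing and covering.* Treat $S_j$ as a unit job restricted to $S_j$, or as a covering constraint. Then $\mathbb E N(x)\ge\mathbb E\,x(W)\ge J/K$, while $\mathbf 1_V$ is feasible. Scaling the jobs makes any additive constant negligible.

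*Packing.* The elements of $S_j$ arrive in stage $j$. Since $x(W)\le N(x)\le1$, the expected value obtained is at most $K$. The feasible vector $\mathbf 1_V/I$ has value $J/I$.

*Paging.* Add a set $Z$ of $k-K$ pages and one further page $z$. Use the norm
$$N'(x)=N(x|_X)+\sum_{i\in Z}|x_i|+|x_z|/J.$$
Stage $j$ repeats the following $\ell$ times: request $z$, then all $k$ pages of $S_j\cup Z$. When $z$ is served, one of those $k$ pages is absent. So each repetition fetches a page of $S_j\cup Z$, and
$$\mathbb E N'(x)\ge\mathbb E[x(W)+x(Z)]\ge\ell J/K.$$
Offline, keep the $k-1$ pages of $Z\cup(S_j\setminus V)$ throughout stage $j$. The last slot alternates between $z$ and the page of $V\cap S_j$. This costs at most $\ell(I+1)+O(1)$, where the constant does not depend on $\ell$. Let $\ell\to\infty$. ∎

Unused coordinates can always be added to reach a larger dimension.

### 2.2 Two choices

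**Proposition 6.** For every $d\ge1$ there is a hard system with $K=2$, $|X|=2d^3$ and $\Gamma=d/10$.

*Proof.* For each $\gamma\in[d]$ fix a function $h_\gamma$ from binary strings of length less than $d$ to $[d]$. Let $\omega$ be uniform in $\{0,1\}^d$. For $(t,\gamma)\in[d]^2$, in lexicographic order, put
$$S_{t,\gamma}=\{(t,\gamma,h_\gamma(\omega_{<t}),c):c\in\{0,1\}\}.$$
The set $W$ takes $c=\omega_t$, and $V$ takes $c=1-\omega_t$. Property (H1) is immediate, and $V(\omega)\cap W(\omega)=\emptyset$.

Suppose $\omega$ and $\omega'$ first differ at $t_0$. Then $V(\omega)\cap W(\omega')$ has no elements with $t<t_0$ and has $d$ elements with $t=t_0$. Each further element needs a collision $h_\gamma(\omega_{<t})=h_\gamma(\omega'_{<t})$ with $t>t_0$.

Choose all values of the functions independently and uniformly. There are at most $d^2$ possible collisions. They are independent and each has probability $1/d$, so their number $Y$ satisfies $\mathbb E2^Y\le e^d$. Hence $\Pr[Y\ge4d]\le(e/16)^d$. A union bound over the $4^d$ pairs shows that some choice satisfies (H2) with $I=5d$. Finally, $J=d^2$. ∎

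### 2.3 The main construction

We now place coins on the nodes of a tree. The sets $V(\omega)$ and $W(\omega')$ will be able to meet at a leaf only if all coins on its path disagree. Because of this, a very short record of the past distinguishes $\omega$ from $\omega'$ at all but one of the leaves that matter. We spread this record over many nodes using a Reed–Solomon code.

The nesting of coins is inspired by Qiu's iterated martingales [Q]. The coding step is what keeps the dimension nearly quadratic in the gap.

**Proposition 7.** For all integers $r,d\ge2$ there is a hard system with
$$K=2^{r^2},\qquad |X|\le 2^{r^2+r}d^{\,2r^2+r},\qquad \Gamma=\frac{d^{\,r^2-r}}{2^{r^2+1}r^{2r}}.$$

*Proof.* Put $m=r^2$ and $L=d^r$. Choose a prime $q$ with $L\le q\le 2L$, and identify $\Lambda=[d]^r$ with a subset of $\mathbb F_q$.

**Coins and records.** Take the complete $d$-ary tree of depth $m$, whose nodes are strings over $[d]$. An outcome $\omega$ assigns an independent fair bit to every non-root node.

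The *record* $R_\omega(u)$ of a node $u=(a_1,\dots,a_j)$ lists the bits at the nodes
$$(a_1,\dots,a_{i-1},a),\qquad 1\le i\le j,\quad a<a_i,$$
in lexicographic order. These nodes are the left siblings of $u$ and of its ancestors. A record has fewer than $md$ bits, and their positions depend only on $u$. The record of a descendant of $u$ extends the record of $u$.

Let $P_{\omega,u}$ be the polynomial over $\mathbb F_q$ with coefficient list $R_\omega(u)$. Then
$$R_\omega(u)\ne R_{\omega'}(u)\ \Longrightarrow\ P_{\omega,u}\text{ and }P_{\omega',u}\text{ agree at fewer than }md\text{ points}.\tag{1}$$

**The sets.** A *slot* is a tuple $\tau=(\tau_1,\dots,\tau_{r+1})\in\Lambda^{r+1}$. For $0\le i\le r$, let $u_i$ be the node $\tau_1\cdots\tau_i$, which has depth $ir$. Thus $u_0$ is the root and $u_r$ is a leaf. Define
$$h_\omega(\tau)=\big(P_{\omega,u_1}(\tau_2),\,P_{\omega,u_2}(\tau_3),\,\dots,\,P_{\omega,u_r}(\tau_{r+1})\big)\in\mathbb F_q^r.$$
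Let $X=\Lambda^{r+1}\times\mathbb F_q^r\times\{0,1\}^m$. For the slots in lexicographic order, put
$$S_\tau=\{(\tau,h_\omega(\tau),c):c\in\{0,1\}^m\}.$$
From $S_\tau$, the set $W(\omega)$ takes the element whose $c$ lists the $m$ bits on the path to $u_r$. The set $V(\omega)$ takes the element with the bitwise complementary $c$.

**Property (H1).** The sets up to and including $S_\tau$ depend only on the records of leaves that equal or precede $u_r$. Every bit in such a record belongs to a node all of whose leaves strictly precede $u_r$. No such node lies on the path to $u_r$. The bits on that path are therefore uniform and independent of these sets.

**Property (H2).** Fix $\omega$ and $\omega'$. Call a node *opposed* if the two outcomes differ at every non-root node on the path to it, including the node itself. Call it *clean* if its two records are equal.

*At each depth, at most one opposed node is clean.* To see this, let $u<u'$ be opposed nodes of the same depth. Where their paths split, the node on the path to $u$ is a left sibling of the node on the path to $u'$. Its bit differs in the two outcomes and appears in the record of $u'$. So $u'$ is not clean.

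Each slot contributes at most one element to $V(\omega)\cap W(\omega')$. It contributes only if $u_r$ is opposed and $h_\omega(\tau)=h_{\omega'}(\tau)$. For a contributing slot, let $i\in[r]$ be the least index for which $u_i$ is not clean, and put $i=r+1$ if there is none. We count the contributing slots with a given $i$.

- The node $u_{i-1}$ is opposed and clean. This determines $\tau_1,\dots,\tau_{i-1}$.
- There are at most $L$ choices for $\tau_i$.
- For $j=i,\dots,r$, the node $u_j$ is not clean. Given $\tau_1,\dots,\tau_j$, statement (1) leaves at most $md$ choices for $\tau_{j+1}$.

Therefore
$$|V(\omega)\cap W(\omega')|\le\sum_{i=1}^{r+1}L(md)^{r+1-i}\le 2L(md)^r=:I.$$
We have $J=L^{r+1}$, $K=2^m$ and $|X|=L^{r+1}q^r2^m$. These give the stated parameters. ∎

**Proof of Theorem 1.** Given $n$ and $r$, take the largest $d$ with $2^{r^2+r}d^{2r^2+r}\le n$. If $d\ge2$, then $2d$ violates this inequality, so
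$$\Gamma\ge2^{-O(r^2)}\,n^{\frac{r-1}{2r+1}}=2^{-O(r^2)}\,n^{\frac12-\frac3{4r+2}}.$$
If no $d\ge2$ fits, then $n\le2^{O(r^2)}$, and a lower bound of this form on the ratio is trivial.

For (a), take $r=\Theta(\log^{1/3}n)$ and apply Lemma 5.

For (b), fix $r$ with $3/(4r+2)\le\varepsilon$ and let $k_0=2^{r^2}$. Apply the construction with $n-k\ge n/2$ in place of $n$. The statement for all $k\ge2$ follows in the same way from Proposition 6. ∎

Proposition 6 and Lemma 5 also prove the lower bound in Theorem 4.

### 2.4 A geometric consequence

The UMD constant of a normed space $E$ is the least $C$ such that changing the signs of the differences of an $E$-valued martingale increases its $L^2$ norm by at most a factor $C$. In dimension $n$ it is at most $\sqrt n$, by John's theorem. The spaces in [Q] give a lower bound $n^c$ for some $c>0$.

**Corollary 8.** The largest UMD constant of an $n$-dimensional normed space is $n^{1/2-o(1)}$. This holds already for monotone norms.

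*Proof.* The Bourgain–Stein inequality [HNVW, Section 4.2] states that
$$\Big\|\sum_j\epsilon_j\mathbb E[f_j\mid\mathcal F_j]\Big\|_{L^2(E)}\le C\,\Big\|\sum_j\epsilon_jf_j\Big\|_{L^2(E)}$$
for every filtration $(\mathcal F_j)$, all $f_j\in L^2(E)$, and independent random signs $\epsilon_j$.

Use the norm $N$ of Lemma 5, with $f_j=\mathbf 1_{V\cap S_j}$ and $\mathcal F_j=\sigma(S_1,\dots,S_j)$. The signs have no effect, because the supports are disjoint. The right side is at most $CI$. The conditional expectations form an online fractional assignment, so the left side is at least $J/K$. Hence $C\ge\Gamma$. ∎

## 3. Upper bounds for load balancing

In this section a job may be any nonempty compact set of nonnegative vectors, from which the algorithm chooses one. This covers both integral and fractional load balancing.

We use the standard greedy argument [AAG+]. Let $\Psi(x)=\sum_iG_i(x_i)$ with each $G_i$ convex. For each job, choose the vector that increases $\Psi$ least. Let $x_t$ be the load after $t$ jobs and $x$ the final load. Let $v_t$ be any offline choices, with sum $v$. Greediness and then convexity give
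$$\Psi(x_t)-\Psi(x_{t-1})\le\Psi(x_{t-1}+v_t)-\Psi(x_{t-1})\le\Psi\Big(x+\sum_{s\le t}v_s\Big)-\Psi\Big(x+\sum_{s<t}v_s\Big).$$
Summing over $t$,
$$2\Psi(x)\le\Psi(x+v)+\Psi(0).\tag{2}$$

### 3.1 General norms

The John ellipsoid of a monotone norm is unique, hence invariant under sign changes, hence axis-parallel. So $N$ is within a factor $\sqrt n$ of a weighted Euclidean norm $\|\cdot\|$. With $\Psi=\|\cdot\|^2$, inequality (2) gives $\|x\|\le(1+\sqrt2)\|v\|$. In particular,
$$\beta(N)\le(1+\sqrt2)\sqrt n.$$
For weighted Euclidean norms, [KMS24] gives logarithmic ratios for fractional covering and for packing of polynomially bounded width. The same approximation therefore gives $O(\sqrt n\log n)$ for these problems. The packing instances of Lemma 5 have unit coefficients and $N(e_i)=1$, so they meet the width condition.

### 3.2 Symmetric norms: proof of Theorem 3

First suppose that the offline load satisfies $N(v)\le1$.

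Let $\varphi(j)=N(e_1+\dots+e_j)$ and $\varphi(0)=0$, and interpolate linearly on $[0,n]$. The function $\varphi$ is nondecreasing. Averaging the indicators of the $j$-subsets of $[j+1]$ shows that $\varphi(y)/y$ is nonincreasing. The $j$-th largest coordinate of $v$ is at most $1/\varphi(j)$.

Define $G:[0,\infty)\to[1/n,\infty)$ by
$$G(0)=\frac1n,\qquad G'=\frac13\,G\,\varphi(1/G).$$
Explicitly, $G$ is the inverse of $u\mapsto\int_{1/n}^u\frac{3\,ds}{s\varphi(1/s)}$. Since $u\varphi(1/u)$ is nondecreasing, $G$ is convex. Run the greedy algorithm with $\Psi(x)=\sum_iG(x_i)$.

**The potential stays small.** Wherever $G\ge1/j$, we have $(\ln G)'\le\varphi(j)/3$. So if $v_i$ is the $j$-th largest coordinate of $v$, then
$$G(x_i+v_i)\le e^{1/3}\max\{G(x_i),1/j\}.$$
Summing gives $\Psi(x+v)\le1.4\,(\Psi(x)+H_n)$. Since $\Psi(0)=1$, inequality (2) yields
$$\Psi(x)\le4H_n.\tag{3}$$

**A small potential implies a small norm.** Let $M(u)=|\{i:G(x_i)>u\}|$. Write $x$ as the integral of the indicators of its level sets, and substitute $u=G(y)$:
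$$N(x)\le\int_0^\infty\varphi\big(|\{i:x_i>y\}|\big)\,dy=3\int_{1/n}^\infty\frac{\varphi(M(u))}{u\,\varphi(1/u)}\,du.$$
If $M(u)\ge1/u$, the integrand is at most $M(u)$. Otherwise it is at most $1/u$, and it is zero if also $u\ge1$. Since $\int_0^\infty M(u)\,du=\Psi(x)$,
$$N(x)\le3\ln n+3\Psi(x)\le15H_n.$$

**Unknown optimum.** Ignore jobs that contain the zero vector. Start with a guess $\lambda$ equal to the smallest norm of a vector in the first job, and run the algorithm on loads divided by $\lambda$. Whenever a step would violate (3), double $\lambda$, reset the load used in the potential to zero, and retry the job.

A guess $\lambda\ge\mathrm{OPT}$ never fails, so the guesses sum to at most $4\,\mathrm{OPT}$. The total cost is at most $60H_n\,\mathrm{OPT}$. The paging bounds follow from Theorem 2. ∎

## 4. Factorization: proof of Theorem 2

Both directions use Blackwell's approachability argument [B]. Writing $z^+$ for the coordinatewise positive part, we have
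$$\|(z+h)^+\|_2^2\le\|z^+\|_2^2+2\langle z^+,h\rangle+\|h\|_2^2.\tag{4}$$
In this section, additive constants may depend on every fixed parameter, but not on the input sequence.

### 4.1 Upper bounds

The idea of running weighted paging with changing weights is from [GKP]. Here we choose the weights so that the fault vector tracks the load of an arbitrary load-balancing algorithm.

Weighted paging has a deterministic $k$-competitive algorithm [CKPV] and a randomized $O(\log k)$-competitive algorithm [BBN]. Let $c$ be the relevant ratio. We may assume that these algorithms fetch only requested pages, and that all fetch costs are at most 1.

Fix $\rho>\beta(N)$ and a deterministic $\rho$-competitive fractional load-balancing algorithm $\mathcal L$. Fix a small $\eta>0$ with $1/\eta$ an integer. Put $c'=c+\eta$ and $Q=\{\eta,2\eta,\dots,1\}^n$.

**Epochs.** For $w\in Q$, the *price* of a cost vector $x$ is $\langle w,x\rangle$. Let $\mathrm{OPT}_w(\sigma)$ be the least price of serving $\sigma$ from a freely chosen initial cache. A *$w$-epoch* is a request string that ends as soon as $\mathrm{OPT}_w\ge L$. Every substring of an epoch has $\mathrm{OPT}_w\le L+1$.

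We claim that, for large enough $L$, there is a constant $B$ such that any $w$-epoch or prefix of one can be served online with a cost vector $Y$ satisfying
$$\langle w,\mathbb EY\rangle\le c'L,\qquad\|Y\|_1\le B\ \text{ always}.\tag{5}$$

Empty the cache and run the weighted paging algorithm with the prices as page weights. Its expected price is at most $c(L+k+1)+O(1)$. Since $Q$ is finite, this is at most $(c+\eta/2)L$ for all $w\in Q$ once $L$ is large. As $w_i\ge\eta$, this proves (5) in the deterministic case.

In the randomized case, put $M=2c'(k+1)/\eta$. If the price paid exceeds $ML$, empty the cache and finish the epoch with the deterministic algorithm, at a further price of at most $(k+1)L$. By Markov's inequality this happens with probability at most $c'/M$. It adds at most $\eta L/2$ in expectation and makes the cost bounded. This proves (5).

**The algorithm.** Put $D=B+c'L/\eta$ and $R=D^2/(2\eta L)$, and define
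$$f(z)=\sqrt{R^2+\|z^+\|_2^2}.$$
Start with $z=0$ and repeat:

1. Let $u=z^+/f(z)$. Choose $w\in Q$ with $u\le w\le u+\eta\mathbf 1$.
2. Serve one $w$-epoch as above, with fresh randomness. Let $Y$ be its cost vector.
3. Give $\mathcal L$ the job $p_i=L/w_i$. It returns a load vector $a\ge0$ with $\langle w,a\rangle=L$.
4. Add $h=\mathbb EY-c'a$ to $z$.

The weights, the epoch boundaries and $z$ are deterministic functions of the requests. So the guarantees against an oblivious adversary apply, and the cost vectors of different epochs are independent.

**Analysis.** By (5) and the choice of $w$, we have $\langle u,h\rangle\le c'\eta\|a\|_1$. Also $\|h\|_2\le D$ and $\|a\|_1\ge L$. By (4) and the concavity of the square root,
$$f(z+h)\le f(z)+\langle u,h\rangle+\frac{D^2}{2R}\le f(z)+(c'+1)\eta\|a\|_1.$$
Suppose $T$ epochs are completed, and let $A=\sum_{j\le T}a_j$. Then
$$\sum_j\mathbb EY_j\le c'A+z^+,\qquad\|z^+\|_2\le R+(c'+1)\eta\|A\|_1.$$
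All norms on $\mathbb R^n$ are equivalent. So for a constant $C_N$ depending only on $N$,
$$N\Big(\sum_j\mathbb EY_j\Big)\le\big(c'+C_N(c'+1)\eta\big)N(A)+O(1).$$

In epoch $j$, the optimal paging schedule has a cost vector $v_j$ with $\langle w_j,v_j\rangle\ge L$. A scaled-down copy of $v_j$ is a feasible assignment of job $j$. Therefore $N(A)\le\rho\,\mathrm{OPT}+O(1)$.

It follows that $T\le\|A\|_1/L=O(\mathrm{OPT}+1)$. Independence and boundedness give
$$\mathbb EN\Big(\sum_j(Y_j-\mathbb EY_j)\Big)=O(\sqrt T)\le\eta\,\mathrm{OPT}+O(1).$$
The unfinished epoch costs $O(1)$. Letting $\eta\to0$ and $\rho\to\beta(N)$ gives ratios arbitrarily close to $c\,\beta(N)$. ∎

### 4.2 Lower bounds

We convert paging algorithms into load-balancing algorithms. The first step reduces to finitely many job types.

**Lemma 9.** Suppose that for every finite set $\mathcal J$ of jobs, some deterministic fractional algorithm is $\rho$-competitive on sequences from $\mathcal J$. Then $\beta(N)\le\rho$.

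*Proof.* Fix $\eta\in(0,1)$. For a job $p$, put $\mu=\min_ip_iN(e_i)$, and forbid the machines with $p_iN(e_i)>n\mu/\eta$. In an offline solution with load $v$, move each forbidden portion to its job's minimizing machine. This adds a vector of norm at most $(\eta/n)\sum_iv_iN(e_i)\le\eta N(v)$.

Next, increase each remaining $p_i$ so that $p_iN(e_i)/\mu$ is rounded up to a power of $1+\eta$. The optimum has now grown by at most a factor $(1+\eta)^2$. Each job has the form $\mu q$, with $q$ in a fixed finite set $\mathcal J$.

Let $M_q$ be the sum of the multipliers $\mu$ of the type-$q$ jobs so far. View these jobs as consecutive subintervals of $[0,M_q]$. Maintain that exactly $\lceil M_q\rceil$ copies of $q$ have been given to the algorithm for $\mathcal J$. Split the portion of a job lying in $(j-1,j]$ in the same proportions as the $j$-th copy.

Our load is at most the simulated load. The simulated instance has at most one extra job per type, so its optimum is larger by $O(1)$. Thus $\beta(N)\le(1+\eta)^2\rho$. ∎

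Fix a finite $\mathcal J$. For each $q\in\mathcal J$ and each *allowed* user $i$, meaning $q_i<\infty$, create $k+1$ pages of type $q$ with owner $i$ and cost $q_i$. Take a $\rho$-competitive paging algorithm for these pages. Let
$$\kappa=k+1-2n\ \text{ (deterministic case)},\qquad\kappa=H_{\lfloor(k+1)/n\rfloor-1}\ \text{ (randomized case)}.$$

For any $\eta>0$ and a suitably large $L$, we construct for each $q$ a *block* of requests to type-$q$ pages with two properties:

1. Whatever the past, the algorithm has at least $L$ expected misses in the block.
2. For each allowed $i$, some offline schedule for the block, starting from an empty cache, has expected cost vector at most $(L/\kappa)q_ie_i+\eta L\mathbf 1$.

In both constructions, offline schedule $i$ holds all but one of $k+1$ active pages. It always omits a page of user $i$, namely the one needed furthest in the future.

**Randomized block.** Let $m=\lfloor(k+1)/n\rfloor\ge2$. Activate $k+1$ pages, including at least $m$ for each allowed user. Make $(k+1)L$ independent uniform requests to them. Each request misses with probability at least $1/(k+1)$, which gives property 1.

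Let schedule $i$ choose its omitted page among $m$ fixed pages of user $i$. The times between its misses are independent coupon-collector times with mean $(k+1)H_{m-1}$. By the elementary renewal theorem, it has $(1+o(1))L/\kappa$ expected misses as $L\to\infty$. This gives property 2.

**Deterministic block.** Let $L=\ell^2$. The block has $\ell$ rounds of $\ell$ requests. Maintain a vector $z$ indexed by the allowed users, initially zero.

At the start of a round let $\lambda=z^+/\|z^+\|_1$, or any probability vector if $z^+=0$. Choose integers $m_i\ge\lfloor\kappa\lambda_i\rfloor+1$ with $\sum_i(m_i+1)=k+1$. This is possible because $\kappa+2n=k+1$. Activate $m_i+1$ pages of user $i$, and always request an active page that the algorithm lacks. Property 1 follows.

Let $f_i$ count the requests to user $i$ in the round. Schedule $i$ misses at most $f_i/m_i$ times in the round, apart from $O(k)$ setup fetches. Add $h_i=f_i/m_i-\ell/\kappa$ to $z_i$.

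Since $\lambda_i/m_i\le1/\kappa$ and $\sum_if_i=\ell$, we have $\langle z^+,h\rangle\le0$. Also $|h_i|\le\ell$. By (4), at the end of the block $\|z^+\|_2\le\sqrt n\,\ell^{3/2}=o(L)$. So for every $i$, the sum of $f_i/m_i$ over the rounds is at most $L/\kappa+o(L)$. The setup cost is also $o(L)$, which gives property 2.

**The simulation.** When job $q$ arrives, simulate a block of type $q$. Split the job among the users in proportion to their expected numbers of misses in that block. This is a deterministic online rule. By property 1 and convexity, its total cost is at most $1/L$ times the expected paging cost.

Suppose there are $T$ jobs, with optimal fractional load $v$. For each type, round the total amounts assigned to the machines to adjacent integers, preserving their sum. This gives an integral assignment with load at most $v+O(1)\cdot\mathbf 1$. Serve each block with the schedule of the machine to which its job is assigned. The costs of these schedules are bounded and, in the randomized case, independent. Hence
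$$\mathbb E\,\mathrm{OPT}_{\rm paging}\le\frac L\kappa N(v)+\eta LT\,N(\mathbf 1)+O(\sqrt T+1).$$
We have $T\le C\,N(v)$, where $C$ depends only on $\mathcal J$ and $N$. Letting $\eta\to0$, we obtain ratios arbitrarily close to $\rho/\kappa$ on $\mathcal J$.

Taking any $\rho$ above $R_{\rm det}$ or $R_{\rm rand}$, respectively, Lemma 9 gives $\beta(N)\le\rho/\kappa$. This completes the proof of Theorem 2. ∎

## 5. Vertex cover: the upper bound in Theorem 4

We use minimax duality and posterior martingales, as in [KMPS]. To improve on $\sqrt n$, we combine them with the disambiguation lemma of Alon, Hanneke, Holzman and Moran [AHHM], whose proof we include.

**Lemma 10 ([AHHM]).** Let $\mathcal P$ be a family of pairs $(V,W)$ of disjoint subsets of $[n]$, and let $I\ge1$ be an integer. Suppose that $|V\cap W'|\le I$ for all $(V,W),(V',W')\in\mathcal P$. Then there is a family $\mathcal S$ with $\ln|\mathcal S|=O(I\log^2(n+1))$ such that every pair has a *separator* $S\in\mathcal S$, meaning $V\subseteq S$ and $W\cap S=\emptyset$.

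*Proof.* Say that a subfamily $\mathcal Q$ *shatters* $U$ if, for every $A\subseteq U$, some pair in $\mathcal Q$ has $A\subseteq V$ and $U\setminus A\subseteq W$. Let $s(\mathcal Q)$ count the shattered sets. Shattered sets have size at most $I$, so $1\le s(\mathcal Q)\le(n+1)^I$ for nonempty $\mathcal Q$.

For an element $i$, let $\mathcal Q^+$ and $\mathcal Q^-$ consist of the pairs with $i\in V$ and with $i\in W$, respectively. A set shattered by either one omits $i$ and is shattered by $\mathcal Q$. If both shatter $U$, then $\mathcal Q$ also shatters $U\cup\{i\}$. Hence $s(\mathcal Q^+)+s(\mathcal Q^-)\le s(\mathcal Q)$.

Given a target pair, start with $\mathcal Q=\mathcal P$ and scan $i=1,\dots,n$. Give $i$ the sign whose subfamily has the larger value of $s$, breaking ties toward $+$. If the target lies in the opposite subfamily, flip the sign and replace $\mathcal Q$ by that subfamily.

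Each flip at least halves $s(\mathcal Q)$, so there are at most $I\log_2(n+1)$ flips. The elements with sign $+$ form a separator. This separator is determined by the positions of the flips, which gives the bound. ∎

**Reduction to a known distribution.** By doubling a guess of the optimum and rescaling, it suffices to achieve cost $O(n^{1/3}\log n)$ on edge sequences $\sigma$ that have a cover $V=V(\sigma)$ with $N(\mathbf 1_V)\le1$. A fractional algorithm suffices, because buying each vertex when its value reaches $1/2$ loses only a factor 2. We may assume that $n$ is large.

Ignoring repeated edges, there are finitely many sequences. So the deterministic fractional online algorithms with values in $[0,1]^n$ form a compact convex set. For $x\ge0$, we have $N(x)=\max_{w\in\mathcal B}\langle w,x\rangle$, where $\mathcal B$ is the nonnegative part of the dual unit ball.

By the minimax theorem, it is enough to fix a finitely supported distribution of pairs $(\sigma,w)$ with $w\in\mathcal B$, and to find an online algorithm with
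$$\mathbb E\langle w,x\rangle=O(n^{1/3}\log n).$$
The algorithm knows the distribution but sees only the edges.

Call a vertex $i$ *heavy* if $N(e_i)>1$. Heavy vertices never lie in $V$, and our algorithm never buys them. Set $w$ to zero on the heavy vertices and on $V$. This changes our cost $\langle w,x\rangle$ by at most 1. Now $w\in\mathcal B\cap[0,1]^n$, and for any two outcomes $\omega,\omega'$,
$$\langle w(\omega'),\mathbf 1_{V(\omega)}\rangle\le1.\tag{6}$$

**The algorithm.** Pad the sequences to a common length with empty requests. Let $\mathcal F_t$ be generated by the first $t$ requests, and put
$$v_t=\mathbb E[\mathbf 1_V\mid\mathcal F_t],\qquad w_t=\mathbb E[w\mid\mathcal F_t],\qquad\lambda=n^{-1/3}\ln^2n\le1.$$
If edge $t$ has a heavy endpoint, buy the other endpoint. That vertex lies in $V$ and so costs nothing. Otherwise, name the endpoints $a,b$ so that $v_{t,a}\ge1/2$.

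- **Rule 1.** If $w_{t,a}\le\lambda$, buy $a$.
- **Rule 2.** If $w_{t,a}>\lambda$, buy $b$.

**Cost of Rule 1.** Fix a vertex $i$. Let $E_i$ be the event that Rule 1 buys it, and let $\tau$ be the first time this happens. Optional stopping and Cauchy–Schwarz give
$$\mathbb E[w_i\mathbf 1_{E_i}]=\mathbb E[w_{\tau,i}\mathbf 1_{E_i}]\le\sqrt{2\lambda}\;\mathbb E\big[\sqrt{v_{\tau,i}w_{\tau,i}}\,\mathbf 1_{E_i}\big]\le\sqrt{2\lambda\,v_{0,i}w_{0,i}}.$$
By (6), $\langle v_0,w_0\rangle\le1$. Summing over $i$ and applying Cauchy–Schwarz again, Rule 1 costs at most $\sqrt{2\lambda n}$ in expectation.

**Cost of Rule 2.** Let $\theta$ range over $1/2,1/4,\dots,\theta_0$, where $\theta_0\in(\lambda/4,\lambda/2]$. There are $O(\log n)$ such values. With $W_\theta=\{i:w_i>\theta\}$, we have
$$w_i\le\frac\lambda2+\sum_\theta\theta\,\mathbf 1[i\in W_\theta].\tag{7}$$
By (6), Lemma 10 applies to the pairs $(V,W_\theta)$ with $I=1/\theta$. It gives a family $\mathcal S_\theta$ and a random separator $S_\theta\in\mathcal S_\theta$. Put
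$$\pi_{\theta,t}(S)=\Pr[S_\theta=S\mid\mathcal F_t],\qquad\pi_\theta^*(S)=\max_t\pi_{\theta,t}(S).$$
By Doob's maximal inequality, a $[0,1]$-valued martingale with mean $p$ has expected maximum at most $p+p\ln(1/p)$. Therefore
$$\mathbb E\sum_S\pi^*_\theta(S)\le1+\ln|\mathcal S_\theta|=O(\theta^{-1}\log^2n).\tag{8}$$

Let $Y_\theta(S)$ be the set of vertices $b$ such that some edge $\{a,b\}$ with $a\notin S$ arrived at a time $t$ with $\pi_{\theta,t}(S)>0$. We claim that
$$N(\mathbf 1_{Y_\theta(S)})\le1.$$
Consider the last such time $t$. Some outcome has the same first $t$ edges and has separator $S$. Its cover lies inside $S$, so it must contain every vertex of $Y_\theta(S)$. This proves the claim.

Now define
$$y=\sum_\theta\theta\sum_{S\in\mathcal S_\theta}\pi_\theta^*(S)\,\mathbf 1_{Y_\theta(S)}.$$
The claim and (8) give $\mathbb EN(y)=O(\log^3n)$. If Rule 2 buys $b$ at time $t$, then by (7),
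$$\frac\lambda2<\sum_\theta\theta\Pr[a\in W_\theta\mid\mathcal F_t]\le\sum_\theta\theta\sum_{S\not\ni a}\pi_{\theta,t}(S)\le y_b.$$
So the set bought by Rule 2 has norm at most $2N(y)/\lambda$.

The total expected cost is therefore at most
$$1+\sqrt{2\lambda n}+O(\lambda^{-1}\log^3n)=O(n^{1/3}\log n).\qquad∎$$

## 6. What remains open

Theorem 1 determines the exponent but leaves a factor $\exp(O(\log^{2/3}n))$. For paging with a small fixed cache, such as $k=2$, we show only that the worst-case exponent lies between $1/3$ and $1/2$. The lower bounds in Theorem 2 use weighted pages and $k\ge2n$, so they do not characterize individual norms for smaller caches.
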